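\documentclass[11pt]{amsart}

\usepackage{parskip}
\usepackage{geometry, amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{Contact type hypersurfaces in $\R^4$ are Stein fillable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed hypersurface of contact type in the standard symplectic $4$-space is Stein fillable, as conjectured by Breen, Roy and Wang.
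More generally, a minimal weak symplectic filling can be deformed to a Stein filling whenever it embeds in a closed symplectic $4$-manifold away from a symplectic sphere of non-negative square.
In the appendix, we recall how a plurisubharmonic function for a non-integrable almost complex structure gives rise to a Stein structure.
\end{abstract}

\maketitle

\section{introduction}

We study closed connected hypersurfaces $Y$ in $(\R^4,\omega_{st})$ of \textit{contact type}, that is, transverse to a Liouville vector field defined near $Y$.
Such a hypersurface inherits a contact structure, and the compact domain it bounds is a strong symplectic filling.
In general, weak, strong, exact and Stein fillability are four different conditions on a contact $3$-manifold \cite{El1, Gh, Bo}, and a $4$-dimensional Liouville domain need not have the homotopy type of a $2$-complex \cite{Mc2}.
Hypersurfaces in $\R^4$ are known to be special: for example, Mark and Tosun \cite{MT1} proved that no Brieskorn homology sphere occurs.
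Breen, Roy and Wang \cite[Conjecture 1.7]{BRW} conjectured that every contact type hypersurface in $(\R^4,\omega_{st})$ is Stein fillable.
Their work establishes this for the hypersurfaces obtained by removing a Lagrangian disk from the ball.

We prove the conjecture as a case of a more general theorem.
A compact connected symplectic $4$-manifold $(W,\omega)$ is a \textit{weak filling} of a positive contact structure $\xi$ on $\del W$ if $\omega|_{\xi}>0$.
It is \textit{minimal} if it contains no embedded symplectic sphere of square $-1$.
A \textit{Stein filling} is a compact complex surface whose boundary is the regular maximal level set of a strictly plurisubharmonic function, with the complex tangencies as contact structure (see \cite{CE}).

\begin{theorem}\label{theorem}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold and $S\subset X$ an embedded symplectic sphere with $S\cdot S\geq 0$.
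Suppose that a domain $W\subset X\setminus S$ is a minimal weak filling of $(\del W,\xi)$.
Then:
\begin{enumerate}
\item There are an $\omega$-tame almost complex structure $J$ on $W$ with $J\xi=\xi$ and a strictly $J$-plurisubharmonic function on $W$ having $\del W$ as its regular maximal level set;
\item The manifold $W$ carries the structure of a Stein filling of $(\del W,\xi)$, whose symplectic form is joined to $\omega$ by a path of weak fillings;
\item If $\omega|_W=d\lambda$ and $(W,\lambda)$ is a Liouville domain with $\xi=\ker(\lambda|_{\del W})$, then $\lambda$ is Liouville homotopic to the Liouville form of a Weinstein structure.
\end{enumerate}
\end{theorem}

The closest earlier results concern planar contact manifolds, whose minimal strong and weak fillings deform to Stein fillings by theorems of Wendl \cite{We1} and Niederkr\"uger and Wendl \cite{NW}.
There are extensions to planar spinal open books \cite{LVW, MRW, BRW}.
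All these arguments start from a decomposition of the boundary and extend it to a fibration of the filling.
We have no such decomposition, and use instead the fibration of the ambient manifold by holomorphic spheres, due to Gromov \cite{Gr} and McDuff \cite{Mc1}.
If $W$ has no strictly plurisubharmonic function, the Hahn--Banach theorem produces a compact subset of $W$ on which a local maximum principle holds.
We contradict this principle near an outermost fiber meeting the subset.
No information on how the fibers cut $\del W$ is required.

The first part of the following corollary is the conjecture.

\begin{corollary}\label{cor: R4}
Let $(Y,\xi)$ be a closed connected contact type hypersurface in $(\R^4,\omega_{st})$, and let $W$ be the compact domain bounded by $Y$.
\begin{enumerate}
\item The domain $W$ carries the structure of a Stein filling of $(Y,\xi)$. In particular, $W$ has a decomposition into handles of index at most $2$, and $\pi_1(Y)\to\pi_1(W)$ is surjective.
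\item Every minimal strong filling of $(Y,\xi)$ can be deformed, through weak fillings, to a Stein filling.
\item The domain $W$ is smoothly isotopic in $\C^2$ to a strictly pseudoconvex domain.
\end{enumerate}
\end{corollary}

The theorem also applies to contact manifolds which are only cobordant to planar ones.

\begin{corollary}\label{cor: planar}
Suppose that there is a connected strong symplectic cobordism whose concave boundary is a connected contact manifold $(Y,\xi)$ and whose convex boundary is a planar contact manifold.
If $(Y,\xi)$ is strongly fillable, then it is Stein fillable.
\end{corollary}

In \cite[Question 1.1]{BRW} it is asked whether the exterior of a symplectic surface in a Stein domain admits a Stein structure.
That paper gives a positive answer for push-offs of Lagrangian disks and for planar nearly Lefschetz fibrations.
We obtain one for all the domains above.

\begin{corollary}\label{cor: exterior}
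Let $(W,\lambda)$ be a connected Liouville domain such that $(W,d\lambda)$ embeds symplectically in $(\R^4,\omega_{st})$, or more generally in $X\setminus S$ for a pair $(X,S)$ as in Theorem~\ref{theorem}.
Let $\Sigma\subset W$ be a properly embedded symplectic surface with positively transverse boundary.
Then the complement of an open tubular neighborhood of $\Sigma$, with its corners rounded, admits the structure of a Stein domain.
\end{corollary}

\section{plurisubharmonic functions and holomorphic spheres}

\subsection{Levi forms}

Let $(X,J)$ be an almost complex $4$-manifold with a $J$-invariant Riemannian metric.
All functions and almost complex structures are smooth.
For a real function $f$, write $d^Jf=df\circ J$.

\begin{definition}
The \emph{Levi form} of $f$ is the quadratic form $L_f(v)=-dd^Jf(v,Jv)$ on $TX$.
The function $f$ is \emph{strictly plurisubharmonic} on a subset $A\subset X$ if $L_f$ is positive definite on $T_xX$ for every $x\in A$.
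\end{definition}

We use three elementary formulas.
If $h$ is a $J$-holomorphic map from a domain in $\C$, then
\begin{equation}\label{eqn: Laplace}
\Delta(f\circ h)=L_f(\del_x h).
\end{equation}
At a critical point of $f$ we have
\begin{equation}\label{eqn: Hessian}
L_f(v)=\Hess f(v,v)+\Hess f(Jv,Jv).
\end{equation}
Finally, put $|\del f(v)|=(df(v)^2+df(Jv)^2)^{1/2}$.
For a function $\chi$ of one variable,
\begin{equation}\label{eqn: chain}
L_{\chi\circ f}(v)=\chi'(f)\,L_f(v)+\chi''(f)\,|\del f(v)|^2 .
\end{equation}

The next lemma is standard.

\begin{lemma}\label{lem: boundary}
Let $(W,\omega)$ be a weak filling of $(\del W,\xi)$ and $J$ an $\omega$-tame almost complex structure with $J\xi=\xi$.
On a collar of $\del W$ there is a strictly plurisubharmonic function $\sigma\leq 0$ having $\del W$ as its regular zero set.
Moreover, every closed embedded $J$-holomorphic curve contained in $W$ lies in $\Int W$.
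\end{lemma}

\begin{proof}
Take any function $\sigma_0\leq 0$ on a collar with regular zero set $\del W$.
The form $\alpha=-d^J\sigma_0|_{\del W}$ has kernel $\xi$, and hence $\alpha\wedge d\alpha>0$.
Choose an outward vector $\nu$ such that $J\nu$ is tangent to $\del W$, and a non-zero $v\in\xi$.
Then $(J\nu,v,Jv)$ is a positive basis of $T\del W$, and $\alpha(J\nu)=d\sigma_0(\nu)>0$.
Therefore $L_{\sigma_0}(v)=d\alpha(v,Jv)>0$.
Along $\del W$ the seminorm $|\del\sigma_0|$ vanishes exactly on $\xi$.
By (\ref{eqn: chain}), $\sigma=e^{C\sigma_0}-1$ is strictly plurisubharmonic near $\del W$ for large $C$.

If a curve as in the statement met $\del W$, the restriction of $\sigma$ to it would have a local maximum there.
This contradicts (\ref{eqn: Laplace}).
\end{proof}

\subsection{Peak functions}

We reduce the existence of a strictly plurisubharmonic function to a property of compact subsets.

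\begin{definition}
Let $K\subset X$ be a non-empty compact set.
A \emph{peak function} for $K$ is a function $u$ on an open set $U\subset X$ such that:
\begin{enumerate}
\item The restriction $u|_{K\cap U}$ attains its maximum, and the set $M$ of its maximum points is compact;
\item The function $u$ is strictly plurisubharmonic on $M$.
\end{enumerate}
\end{definition}

The following proposition adapts a known argument of complex analysis to almost complex structures.
This use of the Hahn--Banach theorem goes back to Sullivan \cite{Su} and Harvey and Lawson \cite{HL}.
For its relation to strictly plurisubharmonic functions and to sets with a local maximum principle, see Sibony \cite{Si} and S{\l}odkowski and Tomassini \cite{ST}.

\begin{proposition}\label{prop: duality}
Let $A\subset X$ be compact.
If every non-empty compact subset of $A$ has a peak function, then some function on $X$ is strictly plurisubharmonic on $A$.
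\end{proposition}

\begin{proof}
Let $\widetilde A$ be the compact space of unit tangent vectors of $X$ based at points of $A$.
Suppose that the conclusion fails.
Then the linear subspace
$$\{L_f|_{\widetilde A}\mid f\in C^\infty(X)\}\subset C^0(\widetilde A)$$
misses the open convex cone of positive functions.
By the Hahn--Banach and Riesz theorems, there is a probability measure $\mu$ on $\widetilde A$ with
\begin{equation}\label{eqn: measure}
\int_{\widetilde A}L_f\,d\mu=0\qquad\text{for all } f\in C^\infty(X).
\end{equation}
Let $K\subset A$ be the projection of the support of $\mu$.
It is non-empty and compact, so it has a peak function $u$.
Denote the maximum by $m$ and the set of maximum points by $M$.

Choose an open neighborhood $U_0$ of $M$ whose closure is a compact subset of the domain of $u$ on which $u$ is strictly plurisubharmonic.
There is $\epsilon>0$ such that $u<m-\epsilon$ on $K\cap\del U_0$.
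Hence
$$K_0=\{x\in K\cap\overline{U_0}\mid u(x)\geq m-\epsilon\}$$
is a compact subset of $U_0$.
Take a function $\beta$ supported in $U_0$ and equal to $1$ near $K_0$.
Take also a convex non-decreasing function $\chi$ which vanishes on $(-\infty,m-\epsilon]$ and has $\chi'(m)>0$.
Set $f=\beta\cdot(\chi\circ u)\in C^\infty(X)$.

The function $f$ vanishes near each point of $K\setminus K_0$.
Over $K_0$, formula (\ref{eqn: chain}) gives $L_f\geq\chi'(u)L_u\geq0$, and $L_f$ is positive definite over $M$.
Thus $L_f$ is non-negative on the support of $\mu$ and positive at some point of it.
This contradicts (\ref{eqn: measure}).
\end{proof}

\subsection{Fibrations by holomorphic spheres}

Let $(X,\omega)$ be a closed connected symplectic $4$-manifold.
We quote two results from the theory of holomorphic curves.
The first is a consequence of generic transversality, because a sphere $C$ has index $2c_1(C)-2$ (see \cite[Chapter 2]{We2}).

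\begin{theorem}\label{thm: generic}
Let $J_0$ be an $\omega$-tame almost complex structure and $U\subset X$ an open set.
There is an $\omega$-tame $J$, equal to $J_0$ outside $U$, such that every simple $J$-holomorphic sphere $C$ meeting $U$ satisfies $c_1(C)\geq1$.
\end{theorem}

\begin{theorem}[Gromov \cite{Gr}, McDuff \cite{Mc1}; see also \cite{We2}]\label{thm: fibration}
Let $J$ be an $\omega$-tame almost complex structure such that every simple $J$-holomorphic sphere $C$ satisfies $c_1(C)\geq1$.
Let $S$ be an embedded $J$-holomorphic sphere with $S\cdot S=0$.
Then there are a closed connected surface $B$, a finite set $\Delta\subset B$ and a continuous map $\pi:X\to B$ such that:
\begin{enumerate}
\item Over $B\setminus\Delta$, the map $\pi$ is a smooth fiber bundle whose fibers are embedded $J$-holomorphic spheres, one of which is $S$;
\item The fiber over each point of $\Delta$ consists of two embedded $J$-holomorphic spheres of square $-1$ meeting transversely at one point.
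\end{enumerate}
\end{theorem}

We call the fibers in (1) \emph{regular}, those in (2) \emph{singular}, and the intersection point in (2) the \emph{node}.

\section{proofs of the results}

\subsection{Proof of Theorem \ref{theorem}}

The main step is the following proposition.

\begin{proposition}\label{prop: main}
Let $X$, $J$, $S$ and $\pi$ be as in Theorem~\ref{thm: fibration}, and let $W\subset X\setminus S$ be a weak filling of $(\del W,\xi)$ with $J\xi=\xi$.
Suppose that $W$ contains neither of the two spheres of any singular fiber.
Then some function on $X$ is strictly plurisubharmonic on $W$.
\end{proposition}

\begin{proof}
First we observe that $W$ contains no regular fiber.
Since $\pi$ is a bundle with compact fibers over $B\setminus\Delta$, the set
$$\{b\in B\setminus\Delta\mid\pi^{-1}(b)\subset W\}$$
is closed in $B\setminus\Delta$, and it is open by Lemma~\ref{lem: boundary}.
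It does not contain $\pi(S)$, and $B\setminus\Delta$ is connected.
Hence it is empty.

By Proposition~\ref{prop: duality}, it suffices to find a peak function for an arbitrary non-empty compact set $K\subset W$.
Put $P=\pi(K)$.

\textit{Case 1: $P$ is not contained in $\Delta$.}
The set $P\setminus\Delta$ is non-empty and closed in the connected surface $B\setminus\Delta$, and it misses $\pi(S)$.
So it has a boundary point in $B\setminus\Delta$.
In a coordinate neighborhood of this point disjoint from $\Delta$, choose a small closed round disk whose interior misses $P$ and whose boundary meets $P$.
Replacing it by a smaller, internally tangent disk, we obtain a closed disk $D$ which meets $P$ in a single point $b\in\del D$.

Take a function $\rho$ on $B$, constant outside a compact subset of the coordinate neighborhood, such that $\{\rho\leq0\}=D$ and $d\rho\neq0$ along $\del D$.
Set
$$r=\rho\circ\pi,\qquad F=\pi^{-1}(b).$$
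Then $r$ is smooth, $r\geq0$ on $K$, and the zero set of $r|_K$ is the non-empty set $K\cap F$.

As $F\not\subset W$, we can choose a point $q\in F\setminus K$ and a biholomorphism $z:F\setminus\{q\}\to\C$.
Let $\psi$ be a function on $X$ whose restriction to $F$ equals $|z|^2$ near $K\cap F$.
By (\ref{eqn: Laplace}), $L_\psi$ is positive definite on $TF$ at the points of $K\cap F$.
Hence $K\cap F$ has a compact neighborhood $N\subset\pi^{-1}(B\setminus\Delta)$ on which $dr\neq0$ and $L_\psi$ is positive definite on the vertical bundle $V=\ker d\pi$.

The bundle $V$ is a complex line bundle contained in $\ker dr$.
Over $N$ it is therefore exactly the null space of the seminorm $|\del r|$.
Thus $|\del r(v)|$ is uniformly comparable on $N$ with the length of the component of $v$ orthogonal to $V$.
Moreover, $r$ is constant on each fiber, so the quadratic form $L_r$ vanishes on $V$ by (\ref{eqn: Laplace}).
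Splitting a vector into its components in $V$ and $V^\perp$, we find constants $a,C>0$ such that
\begin{equation}\label{eqn: bounds}
|L_r(v)|\leq C\,|\del r(v)|,\qquad L_\psi(v)\geq a-C\,|\del r(v)|
\end{equation}
for all unit vectors $v$ based at points of $N$.

Fix $c=a/(2C^2)$.
For $\delta>0$, define
$$u_\delta=\psi-c\log(r+\delta)$$
on the open set $\{r>-\delta\}$, which contains $K$.
Let $M_\delta$ be the set of maximum points of $u_\delta|_K$; it is non-empty and compact.
Comparing the value of $u_\delta$ at $x\in M_\delta$ with its value at a point of $K\cap F$, we get
$$r(x)+\delta\leq\delta\exp\Big(\frac{\max\psi-\min\psi}{c}\Big).$$
The right-hand side tends to $0$ with $\delta$, while $r$ has a positive lower bound on $K\setminus\Int N$.
We may thus fix $\delta$ so small that $M_\delta\subset N$ and $r+\delta\leq c$ on $M_\delta$.

Let $v$ be a unit vector based at a point of $M_\delta$, and put $s=|\del r(v)|/(r+\delta)$.
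By (\ref{eqn: chain}) and (\ref{eqn: bounds}),
\begin{align*}
L_{u_\delta}(v)
&=L_\psi(v)-\frac{c\,L_r(v)}{r+\delta}+cs^2\\
&\geq a-C(r+\delta)s-cCs+cs^2\\
&\geq a-2cCs+cs^2\\
&=a-cC^2+c(s-C)^2\ \geq\ a/2 .
\end{align*}
Therefore $u_\delta$ is a peak function for $K$.

\textit{Case 2: $P\subset\Delta$.}
Suppose first that $K$ consists of nodes, so that it is finite.
Choose $p\in K$ and local coordinates $x$ centered at $p$, on a neighborhood containing no other point of $K$.
By (\ref{eqn: Hessian}), $|x|^2$ is a peak function for $K$.

Otherwise, some sphere $E$ of a singular fiber contains a point of $K$ other than the node.
The open subset $E\setminus W$ of $E$ is non-empty by assumption, so it contains a point $q$ different from the node.
Choose a biholomorphism $z:E\setminus\{q\}\to\C$ sending the node to $0$.
The set $M$ of maximum points of $|z|^2$ on $K\cap E$ is compact and does not contain the node.
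Hence $M$ has an open neighborhood $U\subset X\setminus\{q\}$ such that $K\cap U\subset E$.

After shrinking $U$, we may extend $|z|^2$ to a function $\psi$ on $U$ and assume that the squared distance $g$ to $E$ is smooth on $U$.
At the points of $M$, the form $L_\psi$ is positive definite on $TE$.
By (\ref{eqn: Hessian}), we also have $L_g(v)=4|v^\perp|^2$ there, where $v^\perp$ is the component of $v$ normal to $E$.
So $\psi+\kappa g$ is strictly plurisubharmonic on $M$ for a large constant $\kappa$.
It equals $|z|^2$ on $K\cap U$, and thus it is a peak function for $K$.
\end{proof}

We now turn to the theorem.
If $S\cdot S=k>0$, perform small symplectic blow-ups at $k$ points of $S$, away from $W$, and replace $S$ by its proper transform.
We may therefore assume that $S\cdot S=0$.

The bundles $TS\subset TX|_S$ and $\xi\subset TX|_{\del W}$ are symplectic subbundles over disjoint submanifolds.
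Hence some $\omega$-tame almost complex structure $J_0$ preserves both.
Apply Theorem~\ref{thm: generic} with $U=X\setminus(S\cup\del W)$, and call the result $J$.
It still preserves $TS$ and $\xi$.

A non-constant $J$-holomorphic curve cannot lie in $\del W$, since it would be tangent to the contact structure.
So the only simple $J$-holomorphic sphere missing $U$ is $S$, and $c_1(S)=2$.
Thus Theorem~\ref{thm: fibration} applies.
The spheres in its singular fibers are symplectic and have square $-1$, so none of them is contained in the minimal filling $W$.
By Proposition~\ref{prop: main}, there is a strictly plurisubharmonic function on $W$.
Lemma~\ref{lem: patch} modifies it to a function $\phi$ as in (1).

By Proposition~\ref{prop: Stein}, $\lambda_\phi=-d^J\phi$ is, after a small perturbation of $\phi$, the Liouville form of a Weinstein structure on $W$.
This structure is homotopic to that of a Stein filling of $(\del W,\xi)$.
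Both $\omega$ and $d\lambda_\phi$ tame $J$, and hence so do the closed forms
$$(1-t)\,\omega+t\,d\lambda_\phi\qquad(0\leq t\leq1).$$
They are therefore symplectic and positive on $\xi$.
This proves (2).

For (3), note that $\lambda|_{\del W}$ and $\lambda_\phi|_{\del W}$ both have kernel $\xi$, so one is a multiple of the other by a nowhere vanishing function.
The function is positive, because $d\lambda(v,Jv)$ and $d\lambda_\phi(v,Jv)$ are both positive for non-zero $v\in\xi$.
Hence each form $(1-t)\lambda+t\lambda_\phi$ has symplectic differential and restricts to a positive contact form on $\del W$.
These forms give the required Liouville homotopy.
\qed

\begin{remark}\label{rem: exact}
Suppose that $S\cdot S=0$ and that $\omega|_W$ is exact.
Then (1) holds for \emph{every} $\omega$-tame almost complex structure on $W$ preserving $\xi$.
Indeed, extend it to a tame structure $J_0$ on $X$ preserving $TS$.
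By Stokes' theorem, $W$ contains no non-constant holomorphic sphere.
Hence the argument above goes through with $U=X\setminus(S\cup W)$, and the perturbation does not change the structure on $W$.
\end{remark}

\begin{remark}
The disjointness of $W$ and $S$ cannot be dropped.
The domain $T^2\times D^2\subset T^2\times S^2$, with a product symplectic form, weakly fills contact structures on $T^3$ which are not even strongly fillable \cite{El1}.
\end{remark}

\subsection{Proof of Corollary \ref{cor: R4}}

Let $\lambda$ be a primitive of $\omega_{st}$ near $Y$ whose Liouville vector field is transverse to $Y$, with $\xi=\ker(\lambda|_Y)$.
Let $\lambda_0$ be a primitive of $\omega_{st}$ on $\R^4$.
Since $\lambda-\lambda_0$ is closed and $\omega_{st}$ is exact,
$$\int_{\del W}\lambda\wedge\omega_{st}=\int_{\del W}\lambda_0\wedge\omega_{st}=\int_W\omega_{st}^2>0 .$$
As $Y$ is connected, the Liouville vector field points out of $W$ everywhere.
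So $W$ is a strong filling of $(Y,\xi)$, and it is minimal because $\omega_{st}$ is exact.

The domain $W$ lies in the interior of a large bidisk.
This bidisk embeds symplectically in $X=S^2\times S^2$, equipped with a product form of large areas, away from a sphere $S=\{pt\}\times S^2$.
By Theorem~\ref{theorem}, $W$ carries the structure of a Stein filling of $(Y,\xi)$.
A Stein domain of real dimension $4$ is built from handles of index at most $2$.
Dually, it is obtained from a collar of its boundary by attaching handles of index at least $2$, so $\pi_1(Y)\to\pi_1(W)$ is surjective.
This proves (1).

Let $W'$ be any minimal strong filling of $(Y,\xi)$.
After rescaling its symplectic form and inserting a piece of the symplectization, we can glue $W'$ to $X\setminus\Int W$.
The result is a closed connected symplectic manifold containing $S$ in the complement of $W'$.
Thus (2) follows from Theorem~\ref{theorem}.

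For (3) we use a theorem of Gompf \cite{Go}.
It says that a compact codimension-zero submanifold of a complex surface is smoothly isotopic to a Stein domain, provided that its induced complex structure is homotopic, through almost complex structures, to the structure of a Stein domain.
By Theorem~\ref{theorem}(2), the standard complex structure of $\C^2$ and the Stein structure of (1) are tamed by the two ends of a path of symplectic forms on $W$.
Hence they are homotopic, and Gompf's theorem applies.
\qed

\begin{remark}
Mark and Tosun \cite[Question 1.9]{MT2} ask whether the convex side of a contact type hypersurface in $\CP^2$ must be a Weinstein domain.
Theorem~\ref{theorem} gives a positive answer, up to deformation, when the convex side misses a symplectic line or conic.
We do not settle the remaining case.
\end{remark}

\subsection{Proof of Corollary \ref{cor: planar}}

Blowing down, we obtain a minimal strong filling $W$ of $(Y,\xi)$.
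Attaching the cobordism to it gives a strong filling $W_+$ of a planar contact manifold.
By Eliashberg's construction \cite{El2}, $W_+$ embeds in a closed connected symplectic manifold $X$ in which the binding components of a planar open book on $\del W_+$ are capped off by $2$-handles.
As observed by Etnyre \cite{Et}, a capped-off page is an embedded symplectic sphere of square zero.
This sphere is disjoint from $W$, so Theorem~\ref{theorem} shows that $(Y,\xi)$ is Stein fillable.
\qed

\subsection{Proof of Corollary \ref{cor: exterior}}

As before, we may assume that $W\subset X\setminus S$ with $S\cdot S=0$.
Write $\omega=d\lambda$, and let $Z$ be the Liouville vector field.
After an isotopy through symplectic surfaces, supported near the boundary, we may assume that $Z$ is tangent to $\Sigma$ along $\del\Sigma$; this local modification is carried out in \cite[Appendix A]{Ob}.

We first construct a tame almost complex structure for which $\Sigma$ is cut out by a holomorphic function near $\Sigma$.
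Let $T$ be the vector field tangent to $\del\Sigma$ with $\lambda(T)=1$.
Along $\del\Sigma$, take an $\omega$-compatible complex structure $J$ on $\xi$ and set $JZ=\epsilon T$.
For $v=xZ+y\epsilon T+\eta$ with $\eta\in\xi$, we have
$$\omega(v,Jv)=\epsilon(x^2+y^2)+\omega(\eta,J\eta)+\epsilon\big(x\,\omega(\eta,T)+y\,\omega(T,J\eta)\big).$$
This is positive definite for small $\epsilon>0$.
Extend $J$ to a tame complex structure on $TW|_\Sigma$ preserving $T\Sigma$.

Since $\omega$ is exact, $\Sigma$ has no closed component, and its complex normal bundle is trivial.
Thus there is a submersion $w$ from a neighborhood $N$ of $\Sigma$ to $\C$ such that $w^{-1}(0)=\Sigma$ and $dw$ is complex linear along $\Sigma$.
After shrinking $N$, choose a plane field $H$ on $N$ complementary to $\ker dw$, which is $J$-invariant along $\Sigma$ and equal to $\xi$ along $N\cap\del W$.
Extend $J$ over $N$ by taking any extension on $\ker dw$ and the pull-back of $i$ by $dw$ on $H$.
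Then $w$ is $J$-holomorphic, $J$ preserves $\xi$, and $J$ is tame near $\Sigma$.
Shrink $N$ once more and extend $J$ to a tame structure on $W$ preserving $\xi$.

By Remark~\ref{rem: exact}, there is a strictly $J$-plurisubharmonic function $\phi\leq0$ on $W$ with regular zero set $\del W$.
Let $\beta$ be a function compactly supported in $N$ and equal to $1$ near $\Sigma$.
The Levi form of $\log|w|$ vanishes on $N\setminus\Sigma$, so that of $\beta\log|w|$ is bounded on $W\setminus\Sigma$.
Hence, for a small $c>0$ and every constant $R$, the function
$$\phi_R=\phi-c\beta\log|w|-R$$
is strictly plurisubharmonic on $W\setminus\Sigma$.
For large $R$, the set $\{\phi_R>0\}\cup\Sigma$ is the thin tubular neighborhood $\{|w|<e^{(\phi-R)/c}\}$ of $\Sigma$, and the hypersurface $\{\phi_R=0\}$ is regular and transverse to $\del W$.

Let $m_\tau$ be the regularized maximum defined in the appendix.
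For small $\tau>0$, zero is a regular value of the strictly plurisubharmonic function $m_\tau(\phi,\phi_R)$, and $\{m_\tau(\phi,\phi_R)\leq0\}$ is the exterior of $\Sigma$ with its corners rounded.
By Proposition~\ref{prop: Stein}, it admits the structure of a Stein domain.
\qed

\appendix
\section{From plurisubharmonic functions to Stein structures}

The two statements in this appendix are well known; see \cite{EG, DS} and the discussion of almost Stein structures in \cite{LVW}.
We include the arguments because our almost complex structures are not integrable and the forms $-dd^J\phi$ only tame them.

For $\tau>0$, choose a smooth even convex function $\theta$ with $\theta(t)=|t|$ for $|t|\geq\tau$, and set
$$m_\tau(x,y)=\frac{x+y}{2}+\theta\Big(\frac{x-y}{2}\Big).$$
Then $\max(x,y)\leq m_\tau(x,y)\leq\max(x,y)+\tau$, and $m_\tau(x,y)=\max(x,y)$ when $|x-y|\geq2\tau$.
By (\ref{eqn: chain}),
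$$L_{m_\tau(f,g)}\geq\frac{1+\theta'}{2}\,L_f+\frac{1-\theta'}{2}\,L_g .$$
Since $|\theta'|\leq1$, the function $m_\tau(f,g)$ is strictly plurisubharmonic wherever $f$ and $g$ are.

\begin{lemma}\label{lem: patch}
Let $W$ and $J$ be as in Lemma~\ref{lem: boundary}.
If $W$ has a strictly plurisubharmonic function $\psi$, then it has a strictly plurisubharmonic function $\phi\leq0$ with regular zero set $\del W$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the function of Lemma~\ref{lem: boundary}, on a collar $\{-\epsilon\leq\sigma\leq0\}$.
Subtracting a constant, we may assume that $\psi\leq-3$.
Choose $\kappa>0$ with $-\kappa\epsilon<\min\psi-3$.
The function $m_1(\kappa\sigma,\psi)$ equals $\kappa\sigma$ near $\del W$ and equals $\psi$ near $\{\sigma=-\epsilon\}$.
Extend it by $\psi$ to a strictly plurisubharmonic function $\phi$ on $W$.
On the collar, $\phi$ differs from $\max(\kappa\sigma,\psi)$ only where this maximum is less than $-1$, and there by at most $1$.
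Hence $\phi<0$ on $\Int W$.
\end{proof}

\begin{proposition}\label{prop: Stein}
Let $(W,J)$ be a compact almost complex $4$-manifold and $\phi\leq0$ a strictly plurisubharmonic function with regular zero set $\del W$.
Put $\xi=T\del W\cap J(T\del W)$.
After a small perturbation of $\phi$ in $\Int W$, the pair $(-d^J\phi,\phi)$ is a Weinstein structure on $W$ inducing $\xi$.
It is Weinstein homotopic to the Weinstein structure of a Stein filling of $(\del W,\xi)$.
\end{proposition}

\begin{proof}
Strict plurisubharmonicity is a $C^2$-open condition, so we may assume that $\phi$ is Morse.
Put $\lambda_\phi=-d^J\phi$.
The closed form $d\lambda_\phi$ tames $J$, and hence it is symplectic.
Its Liouville vector field $Z$, defined by $\iota_Zd\lambda_\phi=\lambda_\phi$, has length uniformly comparable with $|d\phi|$.
Moreover,
$$d\phi(Z)=\lambda_\phi(JZ)=d\lambda_\phi(Z,JZ)=L_\phi(Z).$$
Therefore $d\phi(Z)\geq\epsilon(|Z|^2+|d\phi|^2)$ for some $\epsilon>0$.
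This says that $Z$ is gradient-like for $\phi$, and it implies that $Z$ points outward along $\del W$.
So $(\lambda_\phi,\phi)$ is a Weinstein structure, and $\ker(\lambda_\phi|_{\del W})=\xi$.

By a theorem of Cieliebak and Eliashberg \cite[Theorem 1.1(a) and Chapter 13]{CE}, which holds in all dimensions, every Weinstein structure on a compact domain is Weinstein homotopic to one coming from a Stein structure.
By Gray's stability theorem, the contact structure induced by this Stein structure is isotopic to $\xi$.
Pulling back by an isotopy of $W$, we may make it equal to $\xi$.
\end{proof}

\end{document}
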